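# Approximate distances avoiding failed vertices: the Thorup–Zwick trade-off for weighted graphs and multiple failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an undirected graph on $n$ vertices with edge weights in $[1,W]$. We seek compact data structures for the following query, where $F$ is any set of at most $f$ vertices and edges.

> *Estimate the distance between $u$ and $v$ when $F$ fails.*

For every $k\ge2$ we give an all-pairs oracle with stretch $2k-1$, size $n^{1+1/k}(f\log nW)^{O(f)}$ and query time $(f\log nW)^{O(1)}$. For constant $f$, it has exactly the stretch of the static oracle of Thorup and Zwick, and it matches their size and query time up to polylogarithmic factors. For constant $f$ we also give a single source oracle with stretch $1+\epsilon$, near-linear size and polylogarithmic query time.

## 1. Introduction

A distance oracle is a data structure that estimates the distance between any two vertices of a preprocessed graph. It has *stretch* $\alpha$ if every estimate lies between the true distance and $\alpha$ times the true distance. Thorup and Zwick [23] constructed oracles with stretch $2k-1$, size $O(kn^{1+1/k})$ and query time $O(k)$. They also showed that, under the girth conjecture of Erdős, any stretch below $2k+1$ requires $\Omega(n^{1+1/k})$ bits.

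In many networks a few nodes or links are out of service at any moment. A *distance sensitivity oracle* receives this set $F$ as part of the query and estimates the distance in $G\setminus F$. Exact answers can need $\Omega(n^2)$ space, even for one source and one failure [13]. It is natural to ask whether approximate answers under failures are any more expensive than static ones.

Khanna and Baswana [18] showed that they are not much more expensive for one failure in an unweighted graph. Their all-pairs oracle has stretch $(2k-1)(1+\epsilon)$, size $O(kn^{1+1/k}\epsilon^{-4}\log^3n)$ and query time $O(k)$. Their single source oracle has stretch $1+\epsilon$ and size $O(n\epsilon^{-3}\log n)$. They left open the cases of weighted graphs and of two or more failed vertices.

Later all-pairs oracles handle several failures, but each loses in stretch, size or query time. In the table, $f$, $\epsilon$ and $c$ are constants, $W$ is polynomial in $n$, and $\gamma>0$ is a trade-off parameter.

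| Reference | Failures | Stretch | Size | Query time |
|---|---|---|---|---|
| Khanna, Baswana [18] (unweighted) | 1 vertex | $(2k-1)(1+\epsilon)$ | $\tilde O(n^{1+1/k})$ | $O(k)$ |
| Chechik et al. [11] | $f$ edges | $(8k-2)(f+1)$ | $\tilde O(n^{1+1/k})$ | $\tilde O(1)$ |
| Bilò et al. [7], $\gamma<1/k$ | $f$ edges | $2k-1$ | $n^{1+1/k+\gamma+o(1)}$ | $\tilde O(n^{1+\frac1k-\frac{\gamma}{k(f+1)}})$ |
| Bilò et al. [5] (unweighted), $\gamma<1/2$ | $f$ edges | $3+\epsilon$ | $\tilde O(n^{2-\gamma/(f+1)})$ | $O(n^\gamma)$ |
| Haeupler et al. [16] | $f$ edges | $O(k^4)$ | $\tilde O(n^{1+1/k})$ | $\tilde O(n^{1/k})$ |
| Duan, Gu, Ren [14] | $f$ vertices | $1+\epsilon$ | $\tilde O(n^{2+1/c})$ | $\tilde O(1)$ |
| Long [19] | $f$ vertices | $O(k^6)$ | $\tilde O(n^{1+1/k})$ | $\tilde O(n^{1/k})$ |
| **This paper**, $k\ge2$ | $f$ vertices and edges | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\tilde O(1)$ |

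For a single source in a weighted graph, stretch $1+\epsilon$ with near-linear size is known for one failure [3, 9]. For two failed edges, Das and Gupta [12] recently obtained size $\tilde O(n^{3/2})$. They pose the problem of achieving subquadratic size for general $f$.

### 1.1 New Results

**Single source approximate distances avoiding failed vertices.** For every constant $f$ we obtain stretch $1+\epsilon$, size $n(\epsilon^{-1}\log nW)^{O(f)}$ and query time $(\epsilon^{-1}\log nW)^{O(f)}$ (Theorem 4.3).

**All-pairs approximate distances avoiding failed vertices.** Our main result, Theorem 5.4, is the oracle in the last row of the table. It extends the theorem of [18] to weighted graphs and multiple failures, and it removes the factor $1+\epsilon$. For constant $f$, its stretch and the exponent in its size are optimal under the girth conjecture. The oracle can be distributed as vertex labels of size $n^{1/k}(f\log nW)^{O(f)}$. The previous distance labels for vertex failures had stretch $O(k^6)$ [19].

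Along the way we show that *any* static oracle can be made fault tolerant at a loss of $1+\epsilon$ in stretch (Theorem 5.2). An earlier reduction of this kind [6] applies to edge failures in unweighted graphs and has a polynomial overhead.

Our structures are randomized and report distances rather than paths. They never underestimate, and with high probability they meet the stretch bound on all queries simultaneously. Two limitations should be noted. The size is exponential in $f$, whereas it is polynomial in $f$ in [11, 16, 19]. Also, for one failure in an unweighted graph, the oracle of [18] answers queries faster than ours.

Several ingredients come from earlier work.

- Running static oracles on subgraphs that avoid the failures is the replacement path covering method of Weimann and Yuster [24], which works for paths with few edges. We use the residue hashing of [17], and a search tree in the spirit of [8, 10].
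- Cutting a tree along heavy paths to handle a failed vertex appears in [18, 21]. Intervals of Euler tours are used in [15].
- Answering a query through a small auxiliary graph follows [10, 14].
- A close first pivot is known to improve the Thorup–Zwick estimate [1, 22].

The new steps are a covering lemma for paths with arbitrarily many edges (Lemma 3.2) and an argument that cancels the additive error of this covering (Section 5.3).

## 2. Preliminaries

Let $G=(V,E)$ have $n\ge4$ vertices and $m$ edges, with weights in $\{0\}\cup[1,W]$. Logarithms are binary. A word holds a distance or an address. The queried vertices are assumed not to have failed. We use the following notation.

- $\delta_H(u,v)$: the distance in a graph $H$.
- $\delta(u,v,F)$: the distance in $G\setminus F$.
- $\mathbf P(u,v,F)$: a fixed simple shortest path from $u$ to $v$ in $G\setminus F$.
- $|Q|$ and $Q[a,b]$: the length of a path $Q$, and its subpath between $a$ and $b$.
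- $h=\lceil\log 4n\rceil$.
- *Scales*: the numbers $0,1,2,4,\dots$, up to the first power of two that is at least $nW$.
- $\mathrm{sc}(\lambda)$: the largest scale not exceeding $\lambda/M$, where $M\ge1$ is a parameter chosen in each application. For $0\le\lambda\le nW$ we have $\lambda<2M\max(\mathrm{sc}(\lambda),1)$.

We use the standard random partition into clusters of small radius.

**Lemma 2.1 ([2, 20]).** *There is a constant $c_0$ with the following property. For every subgraph $H$ of $G$ and every scale $\Delta$, one can sample in near-linear expected time a partition of $H$ into clusters such that:*

1. *each cluster has a rooted spanning tree of weighted depth at most $\Delta$;*
2. *every path $Q$ of $H$ meets at most $1+c_0|Q|\log n/\max(\Delta,1)$ clusters in expectation.*

For $\Delta\ge1$, this is the usual statement that an edge of weight $w$ is cut with probability $O(w\log n/\Delta)$. For $\Delta=0$, take the components formed by the edges of weight zero.

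**Lemma 2.2.** *Let $I,I'$ be disjoint sets of integers in $[0,2^b)$. Among the first $|I||I'|b+1$ primes, there is one modulo which no element of $I$ is congruent to an element of $I'$.*

*Proof.* Each of the $|I||I'|$ differences has at most $b$ prime divisors. ∎

The next lemma allows us to consider only failed vertices in the rest of the paper.

**Lemma 2.3.** *An oracle for $f$ failed vertices and edges can be assembled from $(f\log n)^{O(f)}$ oracles for $2f$ failed vertices, each on a graph with $2n$ vertices. The stretch is preserved, and a query consults $O(f^2\log n)$ of these oracles.*

*Proof.* Number the ordered pairs of vertices by integers below $n^2$. Let $p$ be one of the first $4f^2h+1$ primes, and let $S$ be a set of at most $f$ residues modulo $p$. Form a graph $G_{p,S}$ by replacing each vertex $x$ with two copies $x_0,x_1$ joined by an edge of weight zero. Attach an edge $\{x,y\}$ at $x_1$ if the number of $(x,y)$ has its residue in $S$, and at $x_0$ otherwise.

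Given a query, orient each failed edge arbitrarily as $(x,y)$. For each $p$, let $S$ consist of the residues of these pairs. In $G_{p,S}$, fail $x_1$ for each such pair, fail both copies of each failed vertex, and ask for the distance from $u_0$ to $v_0$. Return the smallest answer.

Every surviving path projects to a walk of the same length in $G\setminus F$. Conversely, consider the at most $2f$ pairs $(x,z)$ in which $x$ is the tail of a failed edge and $\{x,z\}$ lies on $\mathbf P(u,v,F)$. By Lemma 2.2, for some $p$ none of these pairs has its residue in $S$. For this $p$, the path lifts to a surviving path of the same length. ∎

## 3. Separating a path from the failed vertices

We first treat failures inside one shallow tree. We then handle an arbitrary set $F$ by removing such trees in at most $f$ rounds.

### 3.1 The sub-problem: failures in one tree

Let $T$ be a rooted tree of weighted depth at most $\Delta$. At each non-leaf vertex, declare *heavy* the edge to one child with a largest subtree. The *light depth* of a vertex is the number of non-heavy edges on its path to the root. It is at most $\log n$.

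Let $T^\ell$ be the subtree formed by the vertices of light depth at most $\ell$. The *tour* of $T^\ell$ is the sequence produced by a depth first search that lists a vertex on first arrival and after the return from each child.

**Observation 3.1.**

1. *A vertex of light depth exactly $\ell$ occurs at most twice in the tour of $T^\ell$.*
2. *Any two vertices in an interval of the tour are joined by a path of length at most $2\Delta$ that uses only vertices of this interval.*

Indeed, a vertex of light depth $\ell$ retains only its heavy child, and an interval of the tour is a walk in $T$.

Suppose $T$ contains failed vertices, and let $\ell$ be their least light depth. Then $T^\ell$ contains a failed vertex, and each failed vertex in $T^\ell$ cuts the tour at most twice, however large its degree is.

### 3.2 Handling any set of failed vertices

Put $L=\lceil c_1f^2M\log n\rceil$ for a sufficiently large constant $c_1$. A *search tree* of scale $\Delta$ has depth $f$. Each node $\nu$ holds a set $\mathrm{core}(\nu)\subseteq V$ and a list of vertex-disjoint tours. The tours contain exactly the vertices outside the core. The root has core $V$ and no tours.

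At a node $\nu$ of depth less than $f$, partition $G[\mathrm{core}(\nu)]$ using Lemma 2.1. Give each cluster an independent uniform colour from $\{1,\dots,L\}$. The node has one child for each colour $c$ and each $\ell\in\{0,\dots,\lfloor\log n\rfloor\}$. This child inherits the core and tours of $\nu$, with the following change. For every cluster of colour $c$, with spanning tree $T$, it adds the tour of $T^\ell$ and removes the vertices of $T^\ell$ from the core.

A set $F$ of at most $f$ vertices determines a *descent* from the root. While the current core contains a failed vertex, take the cluster $Z$ of the smallest-numbered one. Move to the child given by the colour of $Z$ and the least light depth of a failed vertex in $Z$.

Each step removes a failed vertex from the core, so the descent ends at a node whose core avoids $F$. This node is *active* if every failed vertex occurs at most twice in its tours.

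At an active node, a tour is *damaged* if it contains a failed vertex. A *segment* is a maximal interval of a tour that contains no failed vertex. The *home* of a vertex outside the core is its first occurrence in its tour.

Let $P$ be a path from $u$ to $v$ in $G\setminus F$. Suppose we are given vertex-disjoint subpaths of $P$, called *windows*. An active node *covers* the windows if there are $q\le3f$ vertex-disjoint subpaths $J_1,\dots,J_q$ of $P$, called *jumps*, with the following two properties.

- **(C1)** Both ends of each jump lie in windows, and their homes lie in one segment of a damaged tour.
- **(C2)** Every vertex of a window that is on no jump lies in the core.

Windows and jumps may be single vertices. With the jumps numbered along $P$, they cut $P$ into *hops* $Q_0,\dots,Q_q$. The hop $Q_t$ runs from the last vertex of $J_t$ to the first vertex of $J_{t+1}$, except that $Q_0$ starts at $u$ and $Q_q$ ends at $v$.

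**Lemma 3.2.** *Fix $F$, $P$, and at most $3f+2$ windows, each shorter than $2M\max(\Delta,1)$. With probability at least $1/2$, the descent in a search tree of scale $\Delta$ ends at an active node that covers the windows.*

*Proof.* We follow the descent and maintain a set of disjoint jumps satisfying (C1). Let $U$ be the set of window vertices that are on no jump. We also maintain the following invariants.

- The set $U$ lies in the current core.
- The number of jumps is at most three times the number of failed vertices outside the core.
- Each failed vertex outside the core occurs at most twice in the tours.

At the root there are no jumps, and the invariants hold.

Consider a step. The set $U$ forms at most $6f+2$ subpaths of the windows, and each is a path in the graph being partitioned. The partition and colours at the current node are independent of the earlier steps. By Lemma 2.1, the expected number of clusters meeting $U\cup F$ is at most
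$$7f+2+2c_0(3f+2)M\log n\le L/(2f).$$
The cluster $Z$ does not depend on the colours. Hence, with probability at least $1-1/(2f)$, no other cluster meeting $U\cup F$ has the colour of $Z$. Assume this event.

The only new tour that meets $U\cup F$ is then the tour taken from $Z$. Say it contains $g\ge1$ failed vertices. By Observation 3.1, each of them occurs at most twice. So the tour has at most $2g+1\le3g$ segments.

Scan $P$ from $u$. On reaching a vertex $y\in U$ of this tour, let $z$ be the last vertex of $U$ on $P$ whose home is in the same segment as that of $y$. Make $P[y,z]$ a jump and resume the scan after $z$.

Each segment gives at most one new jump. Since $y,z\in U$, an old jump is either disjoint from $P[y,z]$ or contained in it, and in the latter case we discard it. After the scan, no vertex of the updated set $U$ is on a new tour. Thus all invariants are restored.

There are at most $f$ steps, so all of them succeed with probability at least $1/2$. ∎

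We build $\Theta(f\log n)$ independent search trees for each scale. There are $n^{O(f)}$ choices of $u$, $v$, $F$ and at most $3f+2$ windows on $\mathbf P(u,v,F)$. A union bound gives the following, which we assume from now on.

**Corollary 3.3.** *With probability $1-n^{-\Omega(f)}$, with any desired constant in the exponent, the following holds for all $u,v,F$. Every nonempty family of at most $3f+2$ windows on $\mathbf P(u,v,F)$, with maximum length $\lambda$, is covered by an active node of scale $\mathrm{sc}(\lambda)$.*

The search trees have $(fM\log nW)^{O(f)}$ nodes in total. For a given $F$, only $O(f\log^2nW)$ nodes are active, and they can be found in time $(f\log nW)^{O(1)}$.

### 3.3 Blocks, portals and regions

At each node $\nu$, build a balanced binary tree over the positions of each tour. The intervals corresponding to the nodes of these binary trees are the *blocks* of $\nu$. There are fewer than $4n\le2^h$ blocks, and we number them. Each position lies in at most $h$ blocks. Each interval of a tour is a union of at most $2h$ blocks.

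Let $\nu$ be active, and let $y\notin F$ lie on a damaged tour. Write $B(y)$ for the largest block that contains the home of $y$ and no failed vertex. This block lies in the segment of the home of $y$. Write $\pi(y)$ for its first vertex.

The *portals* of $\nu$ are the first vertices of the maximal failure-free blocks of its damaged tours. In particular, $\pi(y)$ is a portal. Each such block is the sibling of a block containing a failed vertex, so there are at most $2fh$ portals.

Every node $\nu$ has the following *regions*.

- Its core is a region.
- For each of the first $2fh^2+1$ primes $p$ and each residue modulo $p$, there is a *block region*. Its *members* are the blocks whose numbers have this residue. Its vertices are those occurring in its members.

A node thus has $(f\log n)^{O(1)}$ regions. A region is *intact* if it belongs to an active node and avoids $F$. The core of an active node is always intact.

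**Lemma 3.4.** *At an active node, every block $B(y)$ is a member of an intact block region.*

*Proof.* At most $2fh$ blocks contain a failed vertex. Lemma 2.2 separates the number of $B(y)$ from all of their numbers. ∎

## 4. Single source $(1+\epsilon)$-approximate distances avoiding failed vertices

Fix a source $s$ and $0<\epsilon<1$, and put $M=6f/\epsilon$. We guess the lengths of the hops, which turns a distance query into a reachability query in a layered digraph.

### 4.1 The layered digraphs

Take a node $\nu$ of scale $\Delta$ and a sequence $\rho=(\rho_0,\dots,\rho_q)$ with $q\le3f$. Each $\rho_i$ is zero or a power of $1+\epsilon$ in $[1,2nW]$. Define a digraph $D(\nu,\rho)$ with layers $0,\dots,q+1$ as follows.

- Layer $0$ is $\{s\}$, and layer $q+1$ is a copy of $V$.
- Each of the layers $1,\dots,q$ is a copy of the set of positions in the tours of $\nu$. Within such a layer, consecutive positions of a tour are joined in both directions.
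- Let an element of layer $i$ represent the vertex $a$, and let an element of layer $i+1$ represent $b$. There is an arc from the first to the second if $G$ has a path from $a$ to $b$ of length at most $\rho_i$ whose inner vertices lie in $\mathrm{core}(\nu)$. The path may be trivial.

For active $\nu$, obtain $D_F(\nu,\rho)$ by deleting the occurrences of failed vertices from layers $1,\dots,q$. At most $6f^2$ elements are deleted. Call $(\nu,\rho)$ *good for $v$* if the copy of $v$ in the last layer is reachable from $s$ in $D_F(\nu,\rho)$.

**Lemma 4.1.** *The minimum of $\sum_i\rho_i+2q\Delta$ over the pairs good for $v$ lies between $\delta(s,v,F)$ and $(1+2\epsilon)\delta(s,v,F)$.*

*Proof.* Consider a path from $s$ to $v$ in $D_F(\nu,\rho)$. Its arc from layer $i$ to layer $i+1$ represents a path of length at most $\rho_i$ in $G\setminus F$. Within each middle layer it stays in one segment, which can be crossed at cost at most $2\Delta$ by Observation 3.1. This proves the lower bound.

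For the upper bound, let $P=\mathbf P(s,v,F)$ be the only window. Take an active node $\nu$ of scale $\Delta=\mathrm{sc}(|P|)$ that covers it. Round each hop length $|Q_i|$ up to an allowed value $\rho_i$. By (C2), the hops give arcs between consecutive layers. By (C1), the jumps can be replaced by moves within the layers. So $(\nu,\rho)$ is good for $v$. Its value is at most $(1+\epsilon)|P|+6f|P|/M=(1+2\epsilon)|P|$. ∎

### 4.2 Storing the digraphs compactly

We use the following theorem of Baswana, Choudhary and Roditty [4]. For every $g\ge1$, a digraph with a source has a subgraph of in-degree at most $2^g$ that preserves reachability from the source under any failure of at most $g$ arcs. The subgraph can be computed in time $2^g$ times a polynomial.

**Lemma 4.2.** *Let $N$ be a set of vertices in a digraph with source $s$. There is a subset $N'\subseteq N$ of size at most $2^g$ with the following property. After the deletion of any set of at most $g$ vertices other than $s$, if $s$ reaches $N$, then it reaches $N'$.*

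*Proof.* Split each vertex into an arc, and add a sink with an arc from the outgoing copy of each vertex of $N$. Apply the theorem, and let $N'$ correspond to the in-neighbours of the sink in the resulting subgraph. ∎

Consider a block $B$ in a layer $i\ge1$ of $D(\nu,\rho)$. In the last layer, single vertices serve as both blocks and segments. Let $N(B)$ be the set of in-neighbours of $B$ in layer $i-1$. We store only the subset $N'(B)$ given by Lemma 4.2 with $g=6f^2$. The arcs between layers are discarded.

**Query answering.** We test recursively whether an element $x$ is reachable in $D_F(\nu,\rho)$. The source is reachable, and a deleted element is not. Otherwise, write the segment of $x$ as a union of at most $2h$ blocks.

The element $x$ is reachable exactly when some element of $N(B)$ is reachable for one of these blocks $B$. By Lemma 4.2, it suffices to test the elements of the sets $N'(B)$. The recursion has depth at most $3f+1$ and branching at most $2h\cdot2^{6f^2}$.

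We run this test for every active $\nu$ and each of the $(\epsilon^{-1}\log nW)^{O(f)}$ sequences $\rho$, and return the minimum in Lemma 4.1. Each pair $(\nu,\rho)$ occupies $2^{O(f^2)}n$ words. Halving $\epsilon$ and applying Lemma 2.3 gives the following theorem.

**Theorem 4.3.** *Given an undirected graph with weights in $\{0\}\cup[1,W]$, a source $s$, an integer $f\ge1$ and $0<\epsilon<1$, one can build a data structure of size $n\,2^{O(f^2)}(\epsilon^{-1}\log nW)^{O(f)}$ with the following property. With high probability, for every vertex $v$ and every set $F$ of at most $f$ vertices and edges, it reports a $(1+\epsilon)$-approximation of $\delta(s,v,F)$ in time $2^{O(f^3)}(\epsilon^{-1}\log nW)^{O(f)}$.*

## 5. All-pairs $(2k-1)$-approximate distance oracle avoiding failed vertices

We first recall the oracle of Thorup and Zwick [23]. We may assume $2\le k\le\lceil\log n\rceil$, since for larger $k$ we can use $k=\lceil\log n\rceil$. Connected components are treated separately.

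For a connected graph $H$ with at most $n$ vertices, the oracle chooses sets
$$V(H)=A_0\supseteq A_1\supseteq\dots\supseteq A_{k-1}\ne\emptyset,\qquad A_k=\emptyset.$$
Each vertex $b$ stores a nearest vertex $p_i(b)\in A_i$ for each $i<k$, with $p_0(b)=b$. It also stores the set
$$\mathrm{Bunch}(b)=\bigcup_{i<k}\{w\in A_i:\delta_H(b,w)<\delta_H(b,A_{i+1})\},$$
and its distances to all these vertices. The sets $A_i$ can be chosen so that every bunch has $O(kn^{1/k}\log n)$ vertices. The expected construction time is $\tilde O((m+n)n^{1/k})$.

The estimate for a pair $\{x,x'\}$ is the least value of $\delta_H(x,p_i(x))+\delta_H(p_i(x),x')$ with $p_i(x)\in\mathrm{Bunch}(x')$, taken over all $i$ and both orders of the pair. We need the following form of the usual analysis.

**Lemma 5.1.** *The estimate for $a,b$ is at most $(2k-3)d+2\min\{d,\delta_H(b,A_1)\}$, where $d=\delta_H(a,b)$.*

*Proof.* If $b\in\mathrm{Bunch}(a)$, the estimate is $d$. Otherwise $\delta_H(a,A_1)\le d$. So one of the two vertices is within distance $r=\min\{d,\delta_H(b,A_1)\}$ of $A_1$.

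Suppose one of them, $x$, satisfies $\delta_H(x,A_i)\le r+(i-1)d$, and let $x'$ be the other. If $p_i(x)\in\mathrm{Bunch}(x')$, the estimate is at most $2r+(2i-1)d$. If not, then $\delta_H(x',A_{i+1})\le r+id$, and we continue with $x'$ and $i+1$. The first alternative occurs for some $i\le k-1$, because every bunch contains $A_{k-1}$. ∎

### 5.1 The oracle and a first bound on its stretch

In this subsection, the static oracle may be any oracle of stretch $\alpha\ge1$.

Consider every set of at most seven regions, taken from any nodes of any search trees. For each such set, store a static oracle for the subgraph $H$ of $G$ induced by the union of the regions. Call $H$ a *stored graph*, and write $\mathrm{est}_H$ for its estimates. Call $H$ *intact* if all its regions are intact. There are $(fM\log nW)^{O(f)}$ stored graphs, of which $(f\log nW)^{O(1)}$ are intact for a given $F$.

**Query answering.** Given $u,v,F$, find the active nodes, their portals and their intact regions. Build a graph $\mathcal G$ whose vertices are $u$, $v$ and all these portals. It has two kinds of edges.

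- For each intact $H$ and all vertices $a,b$ of $\mathcal G$ that lie in $H$, there is an edge of weight $\mathrm{est}_H(a,b)$.
- For each active node of scale $\Delta$, two of its portals whose blocks lie in the same segment are joined by a *link* of weight $2\Delta$.

Return $\delta_{\mathcal G}(u,v)$. Every edge weight is at least the corresponding distance in $G\setminus F$; for links this follows from Observation 3.1. So the answer is never too small.

For the upper bound, let $P=\mathbf P(u,v,F)$. Let an active node $\nu$ of scale $\Delta$ cover a family of windows that contain $u$ and $v$. Give each end $a$ of a hop a *representative* $\hat a$ in $\mathcal G$. At the start of $Q_0$ this is $u$, and at the end of $Q_q$ it is $v$. Every other end $a$ of a hop is an end of a jump, and we put $\hat a=\pi(a)$. By (C1), the representatives on the two sides of a jump are equal or linked.

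Let $Q$ be a hop from $a$ to $b$. Suppose its inner vertices lie in $\mathrm{core}(\nu)$ together with at most one other intact core. For each end of $Q$ represented by a portal, add a block region given by Lemma 3.4.

These at most four regions induce an intact graph $H$ that contains $Q$. In particular, an end $u$ or $v$ is either in $\mathrm{core}(\nu)$ or is itself an end of a jump. Observation 3.1 gives $\delta_H(a,\hat a),\delta_H(b,\hat b)\le2\Delta$. Therefore
$$\delta_{\mathcal G}(\hat a,\hat b)\le\alpha(|Q|+4\Delta).\tag{1}$$

Put $C=22f\alpha$. Since $q\le3f$, we have $4\alpha(q+1)+2q\le C$. If all hops satisfy (1), then adding the links gives
$$\delta_{\mathcal G}(u,v)\le\alpha\sum_{t=0}^q|Q_t|+C\Delta.\tag{2}$$

Now take $M=22f/\epsilon$, and let $P$ be the only window. The inner vertices of every hop lie in $\mathrm{core}(\nu)$, and $\Delta\le|P|/M$. So (2) is at most $(1+\epsilon)\alpha|P|$. This proves a general reduction.

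**Theorem 5.2.** *Suppose every induced subgraph of $G$ has a distance oracle of stretch $\alpha$, size $S$ and query time $T\ge1$. Then, for $0<\epsilon<1$, the graph $G$ has an oracle for $f$ failed vertices with stretch $(1+\epsilon)\alpha$, size $(S+n)(f\epsilon^{-1}\log nW)^{O(f)}$ and query time $T(f\log nW)^{O(1)}$.*

For example, storing distance matrices gives stretch $1+\epsilon$ with size $n^2(f\epsilon^{-1}\log nW)^{O(f)}$. This removes the factor $n^{1/c}$ from the size in [14].

### 5.2 Gaining from a portal near the path

From now on, the static oracle is that of Thorup and Zwick, and $\alpha=2k-1\ge3$.

We add some entries to each stored graph $H$. Let $b,y$ be vertices of $H$ with $\delta_H(b,y)<\delta_H(b,A_1)$. Consider a block region used to form $H$, belonging to a node of scale $\Delta'$. For each member of this region that contains the home of $y$ at that node, record the value
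$$\delta_H(b,y)+2\Delta'$$
for the pair consisting of $b$ and the first vertex of the member.

By Observation 3.1, this value is at least the distance of the pair in $H$. Since $y\in\mathrm{Bunch}(b)$, at most $7h\,|\mathrm{Bunch}(b)|$ entries are stored at $b$. We let $\mathrm{est}_H$ be the minimum of the Thorup–Zwick estimate and the entries recorded for the pair.

The next lemma improves (1) by $C\Delta$, which is the entire error in (2).

**Lemma 5.3.** *Let $H$ be intact, and let $Q$ be a path in $H$ from $a$ to $b$ through $y$. Let $\hat a,\hat b$ be vertices of $\mathcal G$ with $\delta_H(a,\hat a),\delta_H(b,\hat b)\le2\Delta$. Suppose that $y$ lies on a damaged tour of an active node of scale $\Delta'\ge\Delta$, and that its block $B(y)$ at this node is a member of one of the regions forming $H$. If*
$$|Q[a,y]|\ge C\Delta\qquad\text{and}\qquad|Q[y,b]|\ge C\Delta',$$
*then $\delta_{\mathcal G}(\hat a,\hat b)\le\alpha(|Q|+4\Delta)-C\Delta$.*

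*Proof.* Write $d_1=|Q[a,y]|$ and $d_2=|Q[y,b]|$. Then $\delta_H(\hat b,y)\le d_2+2\Delta$.

**Case 1: $\delta_H(\hat b,A_1)\le\delta_H(\hat b,y)$.** Lemma 5.1 gives
$$\mathrm{est}_H(\hat a,\hat b)\le(\alpha-2)(|Q|+4\Delta)+2(d_2+2\Delta)\le\alpha(|Q|+4\Delta)-2d_1.$$
This suffices because $d_1\ge C\Delta$.

**Case 2: $\delta_H(\hat b,y)<\delta_H(\hat b,A_1)$.** The portal $c=\pi(y)$ is a vertex of $\mathcal G$, and $\delta_H(y,c)\le2\Delta'$. The additional entries give
$$\mathrm{est}_H(c,\hat b)\le d_2+2\Delta+2\Delta'.$$
The usual stretch bound gives
$$\mathrm{est}_H(\hat a,c)\le\alpha(d_1+2\Delta+2\Delta').$$
Since $\alpha\ge3$, we have $2(\alpha+1)\le4(\alpha-1)$. So the sum of the two estimates is at most
$$\alpha(|Q|+4\Delta)-(\alpha-1)d_2+4(\alpha-1)\Delta'\le\alpha(|Q|+4\Delta)-(\alpha-1)(C-4)\Delta'.$$
Finally, $(\alpha-1)(C-4)\Delta'\ge C\Delta$, because $C\ge8$. ∎

### 5.3 Removing the factor $1+\epsilon$

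Set $M=(6f+3)C=O(f^2k)$. We prove that $\delta_{\mathcal G}(u,v)\le\alpha|P|$, where $P=\mathbf P(u,v,F)$.

The idea is to set aside the long hops and cover the rest of $P$ again at a smaller scale. We repeat this until the error vanishes, or is paid for by a long jump or by Lemma 5.3. These stages belong only to the analysis. The query algorithm is unchanged.

Stage $i$ begins with at most $3f+1$ edge-disjoint subpaths of $P$, called *gaps*. At stage $1$ there are none. The windows of stage $i$ are the subpaths that remain when the edges and inner vertices of the gaps are removed from $P$. There are at most $3f+2$ windows, and they contain $u$ and $v$.

Let $\lambda_i$ be the maximum length of a window, and put $\Delta_i=\mathrm{sc}(\lambda_i)$. Choose an active node $\nu_i$ of scale $\Delta_i$ that covers the windows, using Corollary 3.3. This defines the jumps and hops of stage $i$. The following invariants hold at stage $i$.

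- **(I1)** $\Delta_1>\Delta_2>\dots>\Delta_i$.
- **(I2)** Each gap was a hop at some stage $j<i$, called its *birth*. Its length is at least $C\Delta_j>0$, and its inner vertices lie in $\mathrm{core}(\nu_j)$.
- **(I3)** For $i\ge2$, each gap lies in a hop of stage $i-1$, and no such hop contains two gaps.

The ends of the jumps lie in windows. Hence each gap lies within a jump or within a hop of stage $i$. By (C2) and (I2), an inner vertex of a hop lies either in $\mathrm{core}(\nu_i)$ or in the birth core of a gap contained in that hop. In particular, a hop containing at most one gap satisfies (1).

We apply the first of the following cases that holds.

**Case 1: some hop contains two gaps.** Then $i\ge2$. Choose consecutive gaps $\Gamma,\Gamma'$ in this hop, and let $X$ be the window between them. No jump meets $X$, so $X\subseteq\mathrm{core}(\nu_i)$.

We return to stage $i-1$, all of whose hops satisfy (1). By (I3), the gaps lie in distinct hops $Q\supseteq\Gamma$ and $Q'\supseteq\Gamma'$ of that stage. Let $Q$ run from $a$ to $y$, and let $Q'$ end at $b$. The vertex $y$ is an end of a jump of stage $i-1$, and $P[a,b]\subseteq Q\cup X\cup Q'$.

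Form $H$ from the following at most seven intact regions:

- the cores of $\nu_i$ and $\nu_{i-1}$;
- the birth cores of $\Gamma$ and $\Gamma'$;
- block regions of $\nu_{i-1}$ for $y$, and for $a$ and $b$ when these are represented by portals.

Then $H$ contains $P[a,b]$. By (I1) and (I2), both $P[a,y]$ and $P[y,b]$ have length at least $C\Delta_{i-1}$. Lemma 5.3 with $\Delta=\Delta'=\Delta_{i-1}$ gives
$$\delta_{\mathcal G}(\hat a,\hat b)\le\alpha(|P[a,b]|+4\Delta_{i-1})-C\Delta_{i-1}.$$

In the derivation of (2) for stage $i-1$, use this bound in place of the hops from $Q$ to $Q'$ and the links between them. The remaining hops and $P[a,b]$ are edge-disjoint subpaths of $P$. The additive terms total at most $C\Delta_{i-1}$, and they are cancelled. Hence $\delta_{\mathcal G}(u,v)\le\alpha|P|$.

In the remaining cases, every hop of stage $i$ contains at most one gap. So (2) holds with $\Delta=\Delta_i$.

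**Case 2: $\Delta_i=0$, or some jump has length at least $C\Delta_i$.** Then $\sum_t|Q_t|\le|P|-C\Delta_i$, and (2) gives $\delta_{\mathcal G}(u,v)\le\alpha|P|$.

**Case 3: some hop $Q$ contains a gap $\Gamma$ and extends at least $C\Delta_i$ beyond an end $y$ of $\Gamma$.** Since $\Delta_i>0$, the vertex $y$ is neither $u$ nor $v$. So $y$ is an end of a jump of stage $j$, where $j$ is the birth of $\Gamma$. Name the ends $a,b$ of $Q$ so that $\Gamma\subseteq Q[y,b]$. Then
$$|Q[a,y]|\ge C\Delta_i,\qquad|Q[y,b]|\ge C\Delta_j.$$

To the at most four regions used to prove (1) for $Q$, add an intact block region of $\nu_j$ that has $B(y)$ as a member. Lemma 5.3 with $\Delta=\Delta_i$ and $\Delta'=\Delta_j$ improves the bound for $Q$ by $C\Delta_i$. This cancels the error in (2), and again $\delta_{\mathcal G}(u,v)\le\alpha|P|$.

**Case 4: none of the above.** Every jump is shorter than $C\Delta_i$, and hence shorter than every gap. So every gap lies in a hop. Keep the existing gaps. Add as a new gap each hop that contains no gap and has length at least $C\Delta_i$.

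The inner vertices of a new gap lie in $\mathrm{core}(\nu_i)$. Thus (I2) and (I3) hold for the next stage. As the gaps lie in distinct hops, there are at most $3f+1$ of them.

Each new window is made up of the following parts:

- at most $3f$ jumps;
- at most $3f+1$ hops that did not become gaps and contain none;
- at most two pieces of hops that extend beyond the adjacent gaps.

Each part is shorter than $C\Delta_i$. For the last kind, this holds because Case 3 does not apply. Therefore
$$\lambda_{i+1}<(6f+3)C\Delta_i=M\Delta_i.$$
It follows that $\Delta_{i+1}<\Delta_i$, which is (I1). We proceed to stage $i+1$.

There are finitely many scales, so one of the first three cases eventually occurs. This proves the stretch bound.

It remains to collect the costs. Since $M=O(f^2\log n)$, there are $(f\log nW)^{O(f)}$ stored graphs. Each takes $\tilde O(n^{1/k})$ words per vertex. The graph $\mathcal G$ has $(f\log nW)^{O(1)}$ vertices and edges, and each edge weight is found in polylogarithmic time.

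The structure can also be distributed among the vertices. For each node of each search tree, the label of a vertex $x$ holds:

- the cluster, colour and light depth of $x$, and its memberships in the regions;
- its first two tour positions, and whether it has a third;
- the $O(h)$ siblings of the blocks containing these two positions, with their first vertices.

The label also holds the records of $x$ and of all these first vertices in every stored graph. The labels of $u$, $v$ and the failed vertices then determine $\mathcal G$. Lemma 2.3 adds failed edges, and we obtain the main theorem.

**Theorem 5.4.** *Let $G$ be an undirected graph with weights in $\{0\}\cup[1,W]$, and let $k\ge2$ and $f\ge1$ be integers. In expected time $(m+n)n^{1/k}(f\log nW)^{O(f)}$, one can build a data structure of size*
$$n^{1+1/k}(f\log nW)^{O(f)}$$
*with the following property. With high probability, for all vertices $u,v$ and every set $F$ of at most $f$ vertices and edges, it reports in time $(f\log nW)^{O(1)}$ a value $\hat\delta$ satisfying*
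$$\delta(u,v,F)\le\hat\delta\le(2k-1)\,\delta(u,v,F).$$
*The structure can be stored as vertex labels of $n^{1/k}(f\log nW)^{O(f)}$ words each. A query reads only the labels of $u$, $v$, the failed vertices and the ends of the failed edges.*

**Future work.** **(i)** Can stretch $2k-1$ be achieved with size $n^{1+1/k}\,\mathrm{poly}(f,\log nW)$ and a comparable query time? **(ii)** For constant $f$, can the query time be reduced to $O(k)$, and the dependence on $W$ removed?
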